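\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\title{\bf\Large Edge-decompositions of graphs of order $n$ into $O(n)$ single edges and cycles with prescribed lengths modulo $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every graph of order $n$ has an edge-decomposition into $O(kn)$ single edges and cycles of length $r$ modulo $k$, provided that this residue class contains an even number. This condition is necessary, and the bound is sharp up to an absolute constant factor. In particular, $O(n)$ even cycles and single edges always suffice. These results strengthen the Erd\H{o}s--Gallai cycle decomposition conjecture, proved by OpenAI (2026), and give a decomposition version of a theorem due to Bollob\'as (1977) on cycles modulo $k$.
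\end{abstract}

\section{Introduction}
All graphs in this paper are finite and simple. For a graph $G$, we write $V(G)$ and $E(G)$ for its sets of vertices and edges, and $\Gamma_G(v)$ for the neighbourhood of a vertex $v$. The length of a path or cycle $Q$ is written $|Q|$. A {\it chorded cycle} is a graph consisting of a cycle and one chord. We call $G$ {\it $\alpha$-cut-dense} if, for every partition $(S,T)$ of $V(G)$, at least $\alpha|S||T|$ edges join $S$ to $T$. A set $\Lambda$ of even integers is {\it $k$-dense} if it contains at least one of any $k$ consecutive terms of the sequence $4,6,8,\ldots$. A {\it $\Lambda$-cycle} is a cycle whose length lies in $\Lambda$. A {\it $(p,q)$-decomposition} of $G$ is a partition of $E(G)$ into at most $p$ $\Lambda$-cycles and at most $q$ single edges. From now on, $k$ is a positive integer and $\Lambda$ is a $k$-dense set. The constants hidden in $O(\cdot)$ are absolute, and {\it large} means larger than a suitable absolute constant.

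In the 1960s Erd\H{o}s and Gallai made the following conjecture.
\begin{conj}[see \cite{EGP}]\label{conj:EG}
Every graph of order $n$ has an edge-decomposition into $O(n)$ cycles and single edges.
\end{conj}
Removing a longest cycle repeatedly gives the bound $O(n\log n)$. Conlon, Fox, and Sudakov (2014)~\cite{CFS} reduced it to $O(n\log\log n)$, and confirmed the conjecture for random graphs and for graphs of linear minimum degree. For the latter class, Gir\~ao, Granet, K\"uhn, and Osthus (2021)~\cite{GGKO} obtained asymptotically sharp bounds. Next, Buci\'c and Montgomery (2024)~\cite{BM} lowered the general bound to $O(n\log^* n)$. The conjecture was finally settled in a preprint of OpenAI (2026).
\begin{thm}[\cite{OpenAI}]\label{thm:OpenAI}
There is a constant $C$ such that every graph of order $n$ has an edge-decomposition into at most $Cn$ cycles and single edges.
\end{thm}

This statement gives no control over the lengths of the cycles. For a single cycle, such control has long been available. Bollob\'as (1977)~\cite{Bollobas} proved a conjecture of Burr and Erd\H{o}s by showing that a sufficiently large average degree forces a cycle in any given residue class containing an even number. Verstra\"ete (2000) obtained a bound linear in the modulus from the next result.
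\begin{thm}[\cite{Verstraete}]\label{thm:V}
For every integer $t\ge2$, a bipartite graph of average degree at least $4t$ has cycles of $t$ consecutive even lengths.
\end{thm}

This raises the question whether Conjecture~\ref{conj:EG} still holds when all the cycles must have lengths in one residue class. We have not seen this question stated in print. The best bound known to us, even for cycles of even length, is the greedy bound $O(n\log n)$ of Lemma~\ref{lem:greedy}. In this paper, we settle the question, and we only need the permitted even lengths to have bounded gaps.
\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that, for every $k$-dense set $\Lambda$, every graph of order $n$ has an edge-decomposition into at most $Cn\log(2k)$ $\Lambda$-cycles and at most $Ckn$ single edges.
\end{thm}
If a residue class modulo $k$ has even members, then they form a $k$-dense set. If it has none, then no cycle of $K_{\lfloor n/2\rfloor,\lceil n/2\rceil}$ has its length in the class. We therefore obtain a dichotomy.
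\begin{cor}\label{cor:main}
If the residue class $r$ modulo $k$ contains an even number, then every graph of order $n$ has an edge-decomposition into $O(kn)$ single edges and cycles of length $r$ modulo $k$. Otherwise, some graph of order $n$ needs $\lfloor n^2/4\rfloor$ parts.
\end{cor}

Our proof does not use Theorem~\ref{thm:OpenAI}. We have not compared it with the argument of~\cite{OpenAI}, and we claim no priority for the unrestricted case. From~\cite{CFS} (see also~\cite{BM}) we take the scheme of removing long cycles in rounds, passing to small cut-dense subgraphs, and closing the paths of a Lov\'asz decomposition through a random vertex set. By itself, this scheme spends $O(n)$ cycles in each round. We postpone the decomposition of the cut-dense subgraphs, and meanwhile use a few of their edges to join the edges of much later rounds into long $\Lambda$-cycles. As a result, an average vertex is paid for in only a bounded number of rounds.

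\section{Basic tools: paths and long cycles}
This section collects three decomposition results that hold without any density assumption. The first rests on a theorem of Lov\'asz.
\begin{thm}[\cite{Lovasz}]\label{thm:L}
Every graph of order $n$ has an edge-decomposition into at most $n/2$ paths and cycles.
\end{thm}
\begin{cor}[see \cite{BM}]\label{cor:L}
Every graph $G$ has an edge-decomposition into paths such that each vertex is an end of at most two of them. In particular, there are at most $|V(G)|$ paths.
\end{cor}
\begin{proof}
Attach a new leaf to each vertex of even degree and apply Theorem~\ref{thm:L}. All degrees are now odd, so every vertex is an end of some path. By the bound on the number of parts, there are no cycles, and every vertex is an end of exactly one path. Delete the new leaves and discard the trivial paths.
\end{proof}

We shall apply the greedy bound to graphs that have few vertices or few edges.
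\begin{lem}\label{lem:greedy}
Every graph of order $n$ with at most $dn$ edges, where $d\ge2$, has an $(O(n\log d),8kn)$-decomposition.
\end{lem}
\begin{proof}
Suppose that $e\ge 8kn$ edges remain, and put $t=\lfloor e/4n\rfloor\ge2k$. A maximum cut has average degree at least $4t$, so Theorem~\ref{thm:V} gives cycles of $t$ consecutive even lengths. Among the $k$ longest of them is a $\Lambda$-cycle, and its length is at least $t\ge e/8n$. Deleting it multiplies the number of edges by at most $1-1/8n$. Hence fewer than $8kn$ edges remain after $O(n\log d)$ steps.
\end{proof}

For the third result we recall a lemma which goes back to Bondy and Simonovits.
\begin{lem}[\cite{BS,Verstraete}]\label{lem:chord}
Let $\Theta$ be a chorded cycle, and let $(A,B)$ be a partition of $V(\Theta)$ into nonempty sets. Unless $\Theta$ is bipartite with bipartition $(A,B)$, it has a path of length $t$ with one end in $A$ and the other in $B$ for every $1\le t<|V(\Theta)|$.
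\end{lem}

Combined with the breadth-first search argument of the same papers, it shows that a graph without long $\Lambda$-cycles breaks into small pieces with little overlap.
\begin{thm}\label{thm:split}
Let $\ell\ge2k$ and $M\ge1$ be integers, and let $G$ be a graph of order $n$ with no $\Lambda$-cycle of length at least $\ell$. After deleting at most $3n$ edges, $G$ can be edge-decomposed into subgraphs $H_1,\ldots,H_s$ of order at most $M+2\ell$ such that, for every $U\subseteq V(G)$,
$$\sum_{i=1}^s|V(H_i)\cap U|\le 6|U|+\frac{18\ell n}{M}.$$
\end{thm}
\begin{proof}
We may assume that $n>M$. Take a breadth-first search tree in each component, and let $L_i$ be the set of vertices of depth $i$. Split $G$ into three spanning subgraphs. The first has the edges inside the sets $L_i$, the second has the edges between $L_i$ and $L_{i+1}$ for even $i$, and the third has those for odd $i$.

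We claim that none of them contains a chorded cycle $\Theta$ of order at least $2\ell$. Such a $\Theta$ lies inside some $L_i$, or between some $L_i$ and $L_{i+1}$. If $\Theta$ is bipartite, let $S$ be a colour class of $\Theta$ contained in $L_i$. Otherwise, let $S=V(\Theta)\subseteq L_i$. Let $w$ be the deepest common ancestor of $S$, at depth $i-\rho$, where $\rho\ge1$. Choose a child of $w$ whose subtree meets $S$, and let $A$ be the part of $S$ in that subtree. Then $\emptyset\ne A\ne S$, so $A$ is not a colour class of $\Theta$.

By Lemma~\ref{lem:chord}, for each even $t$ with $\ell\le t<\ell+2k$, there is a path of length $t$ in $\Theta$ from $A$ to $V(\Theta)\setminus A$. As $t$ is even, this path ends in $S\setminus A$. The tree path between its ends has length $2\rho$, and all its inner vertices have depth less than $i$. We obtain cycles of $k$ consecutive even lengths $t+2\rho\ge\ell$. One of them is a $\Lambda$-cycle, a contradiction.

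Now fix one of the three subgraphs, and take a depth-first search forest in it, so that every edge joins a vertex to one of its ancestors. Call an edge {\it long} if its ends have distance at least $2\ell$ in the forest. By the claim, no vertex sends two long edges to its ancestors. Delete the long edges, of which there are at most $n$.

Join the roots to a dummy root, and take a closed walk traversing each of the $n$ edges of the resulting tree twice. Cut it into $\lceil 2n/M\rceil\le3n/M$ walks of length at most $M$. Each of them spans a subtree, whose vertex nearest to the dummy root we call its {\it top}. Enlarge the vertex set of each subtree by the $2\ell-1$ nearest proper ancestors of its top (all of them, if there are fewer), and omit the dummy root. Each resulting set has at most $M+2\ell$ vertices. Every remaining edge lies inside one of these sets, and we assign it to one such set.

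A vertex is a non-top vertex of at most two subtrees, because the edge to its parent is traversed twice. Thus the sets meet $U$ at most $2|U|+2\ell\cdot3n/M$ times in total. Summing over the three subgraphs gives the theorem.
\end{proof}

\section{Preliminary results: routers in cut-dense graphs}
Here we show that a cut-dense graph has a small vertex set through which many paths can be closed into $\Lambda$-cycles.

A {\it router} is a connected graph $R$ of large order $N$, together with two disjoint vertex sets $W_1,W_2$ and a family $\mathcal S$ of at most $N^3$ vertex sets that includes every $\Gamma_R(v)$. With $W=W_1\cup W_2$, we require the following properties.
\begin{itemize}
\item[(R1)] We have $|W|\le4N^{0.9}$, and $|S\cap W_i|\ge N^{0.8}$ for all $S\in\mathcal S$ and $i\in\{1,2\}$.
\item[(R2)] Let $u,v$ be distinct vertices, and let $a$ be a positive integer such that $R$ has a $u$--$v$ walk whose length has the parity of $a$. Let $U\subseteq V(R)$ contain at least $N^{0.7}$ vertices of each $S\in\mathcal S$, and let $F\subseteq E(R)$ have maximum degree at most $N^{0.6}$. Then $R-F$ has a $u$--$v$ path $Q$ with all inner vertices in $U$ such that $|Q|\le N^{0.05}$ and $a+|Q|\in\Lambda$.
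\end{itemize}

\subsection{Existence of routers}
We first describe how to reach a given vertex set with many choices at each step.
\begin{lem}\label{lem:rank}
Let $H$ be an $\alpha$-cut-dense graph of order $N$, where $0<\alpha\le1$, and let $A$ be a nonempty vertex set. The vertices can be given integer ranks between $0$ and $2\alpha^{-1}\ln N+1$ such that $A$ is the set of vertices of rank $0$, and every other vertex has at least $\alpha|A|/2$ neighbours of smaller rank.
\end{lem}
\begin{proof}
Let $S\supseteq A$ be the set of vertices ranked so far, and let $T$ be its complement. Give the next rank to all vertices of $T$ with at least $\alpha|S|/2$ neighbours in $S$. The other vertices of $T$ send at most $\alpha|S||T|/2$ edges to $S$, so at least $\alpha|T|/2$ vertices receive this rank. Thus $|T|$ is multiplied by at most $1-\alpha/2$ in each step.
\end{proof}

\begin{thm}\label{thm:router}
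Let $N$ be large and let $k\le N^{0.01}$. Every $N^{-0.01}$-cut-dense graph $G$ of order $N$ has a spanning router that contains all but at most $N^{1.99}$ of its edges.
\end{thm}
\begin{proof}
Let $H$ be a spanning bipartite subgraph of $G$ with the most edges. It contains at least half of every edge cut of $G$, since otherwise swapping the two colours on one side of that cut would give more edges (see \cite[Theorem 2.4]{Hasanvand}). So $H$ is $\alpha$-cut-dense for $\alpha=N^{-0.01}/2$, and its minimum degree is at least $N^{0.99}/3$.

Recall that a graph with $e>0$ edges and at most $N$ vertices has a subgraph of minimum degree at least $e/N$. If $G-E(H)$ has at most $N^{1.99}$ edges, put $R=H$. Otherwise, put $R=G$ and fix a subgraph $B$ of $G-E(H)$ with minimum degree at least $N^{0.99}$.

For each vertex $u$, the independent set $\Gamma_H(u)$ of $H$ meets at least $N^{1.98}/9$ edges of $H$. These edges contain a subgraph $H_u$ of minimum degree at least $N^{0.97}$. The set $A_u=V(H_u)\cap\Gamma_H(u)$ is a colour class of $H_u$, so $|A_u|\ge N^{0.97}$.

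Apply Lemma~\ref{lem:rank} to $H$ with each set $A_u$, and also with $V(B)$ if $B$ exists. Let $\mathcal S$ consist of the following sets:
\begin{itemize}
\item for each of these rankings and each vertex of positive rank, its set of $H$-neighbours of smaller rank;
\item all neighbourhoods in the graphs $R$, $B$, and $H_u$ for $u\in V(G)$.
\end{itemize}
There are at most $N^3$ such sets, and each has at least $N^{0.95}$ vertices. Put each vertex independently into $W_1$ with probability $N^{-0.1}$, into $W_2$ with the same probability, and into neither otherwise. By Chernoff's bound, some outcome satisfies (R1).

To prove (R2), we grow a path from $v$. At a vertex $y$, we shall specify a set $S\in\mathcal S$ of neighbours of $y$. We then move to an unvisited vertex of $(S\cap U)\setminus\{u\}$ that is joined neither to $y$ nor to $u$ by an edge of $F$. This is possible while the path has length at most $N^{0.05}$, because $N^{0.05}+2+2N^{0.6}<N^{0.7}$.

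Suppose first that the $u$--$v$ walks in $H$ do not have the parity of $a$. Then $R\ne H$, so $B$ exists. In this case, begin by following decreasing ranks to $V(B)$ and taking one edge of $B$. In either case, continue by following decreasing ranks to $A_u$, and let $t$ be the length reached at this point. Since $A_u\subseteq\Gamma_H(u)$, the number $a+t+1$ is even.

Choose $j\in\{1,\ldots,k\}$ with $a+t+1+2j\in\Lambda$. Take $2j$ steps in $H_u$, which bring us back to $A_u$, and finish with the edge to $u$. By the rule for choosing vertices, this edge is not in $F$. The total length is at most $10N^{0.01}\ln N+2k+2\le N^{0.05}$.
\end{proof}

\subsection{Edge-decompositions of partly used routers}
Let $R$ be a router of order $N$. A {\it link} is an edge of $R$ with exactly one end in $W$. A {\it connector} is a path of $R$ with all vertices in $W$ and with length at most $N^{0.05}$. We call $R$ {\it lightly used} if some edge-disjoint links and connectors are marked as used, subject to two conditions.
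\begin{itemize}
\item[(U1)] Each vertex outside $W$ lies on at most $N^{0.01}$ used links.
\item[(U2)] There are at most $N^{1.01}$ used connectors, and each vertex lies on at most $\lceil\sqrt N\rceil$ of them.
\end{itemize}
A vertex is {\it busy} in $R$ if it lies on at least $\sqrt N$ used connectors. As long as at most $N^{1.01}+10N$ connectors are used, the number of busy vertices is at most
\begin{equation}\label{eq:busy}
(N^{1.01}+10N)(N^{0.05}+1)/\sqrt N\le N^{0.6}.
\end{equation}
The next theorem decomposes what is left of a lightly used router, together with some extra edges.

\begin{thm}\label{thm:finish}
Let $R$ be a lightly used router of order $N$, and let $X\subseteq V(R)\setminus W$. Let $D$ be a bipartite graph, edge-disjoint from $R$, with bipartition $(X,Y)$, where $Y$ may meet $V(R)$. Suppose that $|Y|\le N$ and that every vertex of $X$ has degree at most $N^{0.01}$ in $D$. Then the union of $D$ and the unused edges of $R$ has an $(O(N),O(kN))$-decomposition.
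\end{thm}
\begin{proof}
We shall form families $\mathcal P_1$ and $\mathcal P_2$ of paths such that the paths of $\mathcal P_i$ avoid $W_i$.

Each edge of $D$ avoids $W_1$ or $W_2$. So we can split $D$ into at most four graphs, each avoiding some $W_i$, such that, when $R$ is bipartite, each of them meets $X$ in only one colour class of $R$. By Corollary~\ref{cor:L}, they decompose into at most $8N$ paths in total. From each path, remove the end edge at every end lying in $Y$. This produces at most $16N$ single edges. The nontrivial paths that remain have even length, and their ends lie in $X$ and are joined by an even walk in $R$. Put each of them into a suitable $\mathcal P_i$. Let $n_i(v)\le N^{0.01}$ be the number of paths now in $\mathcal P_i$ that end at $v$.

For each $i$ and each $v\in V(R)\setminus W_i$, reserve $n_i(v)+3$ unused edges of $R$ from $v$ to $W_i$, and call their ends in $W_i$ their {\it heads}. We require that no edge is reserved twice and that no vertex is the head of more than $\lceil\sqrt N\rceil$ reserved edges. This can be done greedily. Indeed, at most $22N$ edges are reserved, so at most $22\sqrt N$ vertices reach the limit. Moreover, only $O(\sqrt N)$ of the at least $N^{0.8}$ edges from $v$ to $W_i$ are used or already reserved.

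Consider the edges of $R$ that are neither used nor reserved and have at most one end in $W$. Split them into a graph avoiding $W_1$ and a graph avoiding $W_2$. Apply Corollary~\ref{cor:L} to both, and add the resulting paths to $\mathcal P_1$ and $\mathcal P_2$, respectively. There are now at most $10N$ paths, and at most $n_i(v)+2$ paths of $\mathcal P_i$ end at $v$.

We close these paths one at a time. Given a path of $\mathcal P_i$, each of its ends still has at least two of its reserved edges to $W_i$. Hence it extends by reserved edges to a path $P$ whose ends $u,v$ are distinct vertices of $W_i$ and whose inner vertices avoid $W_i$. By construction, $R$ has a $u$--$v$ walk whose length has the parity of $|P|$.

Let $U$ be the set of non-busy vertices of $W_i$. Let $F$ be the set of edges inside $W$ that were reserved or lie on used connectors. By (R1) and~\eqref{eq:busy}, $U$ contains at least $N^{0.7}$ vertices of each $S\in\mathcal S$. Once a vertex is busy, it enters a new connector only as the head of a reserved edge. Thus $F$ has maximum degree at most $4\lceil\sqrt N\rceil+3\le N^{0.6}$. Now (R2), with $a=|P|$, gives a connector $Q$ inside $W_i$ such that $P\cup Q$ is a $\Lambda$-cycle. Mark $Q$ as used and proceed to the next path.

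At the end, take the leftover reserved edges as single edges. All other remaining edges lie inside $W$. Since $|W|\le4N^{0.9}$, Lemma~\ref{lem:greedy} gives them an $(O(N),O(kN))$-decomposition.
\end{proof}

\section{Sparse graphs attached to routers}
In this section, routers are used to join many edges of a much sparser graph into one $\Lambda$-cycle. When several routers are present, we write $N_R$ and $W_R$ for the order and the set $W$ of the router $R$. The routers may share vertices.

\begin{thm}\label{thm:absorb}
Let $d$ be large, and let $L$ be a graph on a set $V$ of $n$ vertices. Let $\mathcal R$ be a family of lightly used routers with vertices in $V$, edge-disjoint from each other and from $L$. Let $X_R\subseteq V(R)$, for $R\in\mathcal R$, be pairwise disjoint sets whose union $X$ is disjoint from $Z=\bigcup_{R\in\mathcal R}W_R$. Assume the following.
\begin{itemize}
\item[{\rm(A1)}] $N_R\ge d^{10}$ for all $R\in\mathcal R$, and $\sum_{R\in\mathcal R}N_R^{0.91}\le n/d^{20}$.
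\item[{\rm(A2)}] $L$ has at least $6n$ edges, each with an end in $X$, and every vertex of $X$ has degree at most $d^2$ in $L$.
\item[{\rm(A3)}] For each $R\in\mathcal R$, no vertex has more than $N_R^{0.01}$ $L$-neighbours in $X_R$.
\end{itemize}
Then there is a $\Lambda$-cycle $C$, consisting of at least $d^2$ edges of $L$, some unused links, and one connector, with the following properties:
\begin{itemize}
\item Each link of a router $R$ on $C$ has an end in $X_R$, and the other edge of $C$ at this end belongs to $L$.
\item The connector belongs to a router that has a link on $C$, and it contains no used edge and no busy vertex of that router.
\end{itemize}
\end{thm}
\begin{proof}
A uniformly random subset of $X$ contains exactly one end of any given edge of $L$ with probability $1/2$. So we can fix $X'\subseteq X$ such that at least $3n$ edges have exactly one end in $X'$. Pairing these edges at their other ends gives at least $n$ edge-disjoint paths $xzy$ with $x,y\in X'$ and $z\notin X'$. By (A2), we can greedily select at least $n/2d^2$ of them so that no two share an end. Call the selected paths {\it cherries}, call $z$ the {\it centre} of $xzy$, and fix a first end $x$ for each cherry.

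Let $Y$ consist of $Z$ and all vertices that are centres of at least $d^6$ cherries. Then $Y\cap X'=\emptyset$. There are at most $n/2$ cherries, so
$$|Z|\le 4n/d^{20}\qquad\text{and}\qquad |Y|\le n/2d^6+|Z|\le n/d^6.$$
For $x\in X_R$, let $A(x)$ be the set of non-busy vertices in the set $W_1$ of $R$ that are joined to $x$ by an unused link of $R$. By (R1), (U1), and~\eqref{eq:busy}, we have $|A(x)|\ge N_R^{0.8}/2\ge5d^3$.

We build a simple graph $J$ on $Y$ whose edges are represented by paths. Process, in any order, all cherries with centre in $Y$, and one cherry for each centre outside $Y$. For a cherry $xzy$, proceed as follows.
\begin{itemize}
\item If $z\in Y$, look for $w\in A(x)\setminus\{z\}$ such that $zw$ is not yet an edge of $J$. Add this edge, represented by the path $zxw$.
\item If $z\notin Y$, look for distinct $w\in A(x)$ and $w'\in A(y)$ such that $ww'$ is not yet an edge of $J$. Add this edge, represented by the path $wxzyw'$.
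\end{itemize}
The cherry {\it fails} if no such choice exists. The representing paths have even length, they are internally disjoint, and their inner vertices avoid $Y$. Each contains an edge of $L$ and a distinguished link $xw$.

We claim that $J$ has a nonempty subgraph $J'$ with $|E(J')|\ge d^3|V(J')|$. Suppose not. If a cherry with $z\notin Y$ failed, then $J$ would contain all edges between two disjoint subsets of $A(x)$ and $A(y)$ of size $\lceil2d^3\rceil$, which give such a subgraph. So every centre outside $Y$ contributes an edge inside $Z$. There are at most $d^3|Z|$ such edges, and hence at most $d^9|Z|$ cherries have their centre outside $Y$. Of the cherries with centre in $Y$, at most $d^3|Y|$ do not fail.

For $R\in\mathcal R$, let $T_R$ be the set of centres of failed cherries with first end in $X_R$. Each vertex of $T_R$ has at least $4d^3$ $J$-neighbours in $W_R$, so $T_R\cup W_R$ spans at least $2d^3|T_R|$ edges of $J$. This forces $|T_R|<|W_R|$. By (A3), at most $N_R^{0.01}|W_R|\le4N_R^{0.91}$ failed cherries have their first end in $X_R$. Altogether, the number of cherries is at most
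$$\frac{4n}{d^{11}}+\frac{n}{d^3}+\frac{4n}{d^{20}}<\frac{n}{2d^2}.$$
This contradiction proves the claim.

It remains to choose a cycle in $J'$ while keeping room to correct its length. Let $U$ be a uniformly random subset of $V$. Consider an edge of $J'$, and let $R$, with its sets $W_1$ and $\mathcal S$, be the router containing its distinguished link. Say that the edge {\it survives} if its representing path lies inside $U$ and
$$|(S\cap W_1)\setminus U|\ge N_R^{0.8}/3\qquad\text{for every }S\in\mathcal S.$$
The first condition holds with probability at least $1/32$. By Chernoff's bound, the second fails with probability at most $1/160$. So for some $U$, at least $d^3|V(J')|/40$ edges survive. They contain a subgraph of minimum degree at least $d^3/40$, and hence a cycle of length at least $d^2$. Its representing paths form an even cycle $C_0$ inside $U$ with at least $d^2$ edges of $L$.

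Take a distinguished link $xw$ on $C_0$, and let $R$ be its router. Since $\Gamma_R(x)\in\mathcal S$, the survival condition, (U1), and~\eqref{eq:busy} give a vertex $w^*\in A(x)\setminus U$. The walk $wxw^*$ is even. We apply (R2) to $w$ and $w^*$ with $a=|C_0|$, allowing the non-busy vertices of $W_1\setminus U$ and forbidding the edges of used connectors. Its hypotheses follow from the survival condition, \eqref{eq:busy}, and (U2). We obtain a connector $Q$ which meets $C_0$ only in $w$ and satisfies $|C_0|+|Q|\in\Lambda$. Replacing the edge $xw$ of $C_0$ by $xw^*$ and $Q$ gives the required cycle.
\end{proof}

\section{Arbitrary graphs}
We now combine Theorems~\ref{thm:split}, \ref{thm:router}, \ref{thm:finish}, and~\ref{thm:absorb} to obtain Theorem~\ref{thm:main}, which we restate in the notation used above.

\begin{thm}\label{thm:final}
Every graph $G$ of order $n$ has an $(O(n\log(2k)),O(kn))$-decomposition.
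\end{thm}
\begin{proof}
Let $K=\max\{K_0,k^{200}\}$, where $K_0$ is a large absolute constant. Put $d_0=n$ and $d_{j+1}=d_j^{0.999}$. We perform one round for each $j$ with $d_j\ge K$. Since $K_0$ is large, the numbers $d_j^{-0.001}$ at least double from one round to the next. Hence, summing over all rounds,
\begin{equation}\label{eq:sum}
\sum_j d_j^{-0.001}\le 2K^{-0.001}\le1.
\end{equation}
Put $c=7000$, so that $d_{j-c}\ge d_j^{1000}$ for $j\ge c$.

We keep a {\it current graph} on $V(G)$, which starts as $G$ and only loses edges. At the start of round $j$, it will have at most $nd_j$ edges. Round $j$ will set aside some routers, each of order at least $d_j^{0.99}$, with total order at most $7n$. These routers become {\it active} in round $j+c$, and all routers will stay lightly used.

Consider round $j$, and write $d=d_j$. Every active router has order at least $d^{990}$, and by~\eqref{eq:sum},
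\begin{equation}\label{eq:active}
\sum_{R\text{ active}}N_R^{0.91}\le\sum_{i\le j-c}7n\,d_i^{-0.08}\le7n\,d^{-79}\le n/d^{20}.
\end{equation}
Call a vertex {\it exceptional} in round $j$ if its current degree at the start of the round exceeds $d^2$, or if it lies in $W_R$ for some active router $R$. The set $Z_j$ of exceptional vertices satisfies
\begin{equation}\label{eq:exceptional}
|Z_j|\le 2n/d+4n/d^{20}\le3n/d.
\end{equation}
The round has four steps.

\medskip\noindent{\bf Step 1: assigning vertices to routers.}
Treat the routers $R$ of round $j-c$, if any, one at a time. Let $X_R$ consist of the vertices of $V(R)\setminus Z_j$ that have not yet been assigned to any router, and {\it assign} them to $R$ permanently. Each of them has current degree at most $d^2\le N_R^{0.01}$.

Let $Y_R$ be the set of vertices with more than $N_R^{0.01}$ current neighbours in $X_R$. Then $|Y_R|\le N_R$ and $X_R\cap Y_R=\emptyset$. Remove all current edges between $X_R$ and $Y_R$, and store them as a graph $D_R$. From now on, no vertex has more than $N_R^{0.01}$ current neighbours in $X_R$.

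\medskip\noindent{\bf Step 2: removing edges at assigned vertices.}
Let $X^j$ be the set of assigned vertices outside $Z_j$, and let $L$ consist of the current edges meeting $X^j$. While $L$ has at least $6n$ edges, apply Theorem~\ref{thm:absorb} to the active routers with the sets $X_R\setminus Z_j$. Its hypotheses hold by~\eqref{eq:active}, the definition of $Z_j$, and Step~1. Put the resulting cycle into the decomposition, remove its $L$-edges from $L$ and from the current graph, and mark its links and connector as used. This step produces at most $nd/d^2=n/d$ cycles.

Whenever a link of $R$ is used at $x\in X_R$, the current degree of $x$ drops. This degree was at most $N_R^{0.01}$ when $x$ was assigned, so (U1) holds throughout all rounds. Each used connector of $R$ comes with a used link of $R$ and avoids the busy vertices, so (U2) holds as well.

\medskip\noindent{\bf Step 3: removing long cycles.}
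Let $G'$ be the graph on $V(G)$ formed by the current edges that avoid $X^j$, and put $\ell=\lceil d^{1.001}\rceil$. As long as $G'$ has a $\Lambda$-cycle of length at least $\ell$, move it into the decomposition. This step produces at most $nd^{-0.001}$ cycles.

\medskip\noindent{\bf Step 4: creating routers.}
Apply Theorem~\ref{thm:split} to what remains of $G'$, with $M=\lceil d^{1.002}\rceil$. All but $3n$ of its edges lie in pieces of order at most $d^{1.003}$. The total order of these pieces is at most $6n+36nd^{-0.001}\le7n$.

Consider a piece of order $m$. Split it repeatedly along partitions $(S,T)$ with fewer than $d^{-0.009}|S||T|$ crossing edges, until all its parts are $d^{-0.009}$-cut-dense. At most $d^{-0.009}m^2$ edges join different parts, and at most $md^{0.99}$ edges lie in parts of order less than $d^{0.99}$.

A part of order $N\ge d^{0.99}$ is $N^{-0.01}$-cut-dense and satisfies $k\le N^{0.01}$. By Theorem~\ref{thm:router}, it has a spanning router missing at most $N^{1.99}\le Nd^{0.993}$ of its edges. Remove the edges of all these routers from the current graph and set the routers aside. At most $3md^{0.994}$ edges of the piece remain. Consequently, the current graph now has at most
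$$6n+3n+21nd^{0.994}\le nd^{0.999}=nd_{j+1}$$
edges, as required for the next round.

\medskip
We next bound the total order of all routers. Let $V_j$ be the set of vertices lying in routers of round $j$. Routers from the same piece are vertex-disjoint. So Theorem~\ref{thm:split}, with $U=V_j$, shows that the routers of round $j$ have total order at most $6|V_j|+36nd_j^{-0.001}$.

Fix a vertex $v$, and let $e(v)$ be the number of rounds in which it is exceptional. Among the rounds $i$ with $v\in V_i$, at most $e(v)$ have the property that $i+c$ is a round and $v\in Z_{i+c}$. Suppose that some round $i$ with $v\in V_i$ lacks this property, and take the first one. If $i+c$ is a round, then $v$ is assigned by the end of Step~1 of that round. Since the routers of round $j$ avoid $X^j$, every round $j\ge i+c$ with $v\in V_j$ then has $v\in Z_j$. Hence $v$ belongs to at most $c+2e(v)$ of the sets $V_j$. By~\eqref{eq:sum} and~\eqref{eq:exceptional}, we get $\sum_j|V_j|\le(c+6)n$, and therefore
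$$\sum_R N_R\le6(c+6)n+36n=O(n).$$

After the last round, apply Theorem~\ref{thm:finish} to each router $R$ with the graph $D_R$, taking $D_R$ empty if $R$ never became active. This gives $O(n)$ $\Lambda$-cycles and $O(kn)$ single edges in total. By~\eqref{eq:sum}, Steps~2 and~3 produced at most $2n$ cycles over all rounds. Finally, the current graph has at most $Kn$ edges, so Lemma~\ref{lem:greedy} gives it an $(O(n\log(2k)),8kn)$-decomposition. Every edge of $G$ has now been used exactly once.
\end{proof}

\begin{remark}
The total number $O(kn)$ of parts cannot be reduced. Let $2\le k\le n/2$, and let $\Lambda$ be the $k$-dense set of multiples of $2k$. Every cycle of $K_{k-1,n-k+1}$ has length at most $2k-2$, so this graph needs $(k-1)(n-k+1)\ge kn/4$ single edges. This example does not show that the factor $\log(2k)$ in the number of cycles is needed; that factor comes only from the last application of Lemma~\ref{lem:greedy}.
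\end{remark}

\end{document}
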